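\documentclass{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newcommand{\lra}{\longrightarrow}
\newcommand{\co}{\colon\!}
\newcommand{\smin}{\smallsetminus}
\newcommand{\map}{\textup{map}}
\newcommand{\alg}{\textup{Alg}}
\DeclareMathOperator*{\colim}{colim}
\newcommand{\sA}{\mathcal A}
\newcommand{\sC}{\mathcal C}
\newcommand{\sD}{\mathcal D}
\newcommand{\sF}{\mathcal F}
\newcommand{\sJ}{\mathcal J}
\newcommand{\sP}{\mathcal P}
\newcommand{\sT}{\mathcal T}
\newcommand{\sK}{\mathsf K}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\FF}{\mathbb F}
\newcommand{\CP}{\mathbb CP}

\begin{document}

\title{Poincar\'e complexes and configuration spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

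\begin{abstract}
Klein showed that the diagonal of a simply connected Poincar\'e complex has a Poincar\'e embedding, so that such a complex has a configuration space of two points. We show that it has configuration spaces of any number of points, and that these form a right module over the little discs operad framed by its own homotopy automorphisms. We also show that every orientable spherical fibration on a complex of dimension $\le n-2$ comes, stably, from a bundle of little $n$-discs operads.
\end{abstract}
\maketitle

\section{Introduction}
The ordered configuration spaces $F_k(M)$ of a closed $d$-manifold $M$ come with a good deal of structure. Points can be permuted and forgotten, and the fibre of $F_{k+1}(M)\to F_k(M)$ is $M$ with $k$ discs removed. A point can also be replaced by a small cluster, which makes the collection a right module over a form of the little $d$-discs operad. Many simply connected Poincar\'e complexes are not homotopy equivalent to manifolds, because their Spivak fibrations do not come from Euclidean bundles \cite{GS}. One can ask whether they have configuration spaces nevertheless.

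For $k=2$ this is the problem of finding a Poincar\'e embedding of the diagonal. Klein showed that there is one in the simply connected case, and he identified the obstruction in general \cite{Kl1}. For $k\ge3$ I know only of algebraic and stable substitutes. Lambrechts and Stanley \cite{LS} attach a candidate rational model to any Poincar\'e duality algebra, and for simply connected smooth manifolds it is a real model \cite{CW,Id1}. The stable homotopy type of $F_k(M)$ has a description in terms of the homotopy type of $M$ \cite{AK,Mal}. Unstably, Idrissi \cite{Id2} has compared configuration spaces of at most $c$ points in homotopy equivalent $c$-connected manifolds.

\smallskip
The main result here, theorem~\ref{thm-main}, is that every simply connected Poincar\'e complex has configuration spaces of all cardinalities, with all the structure just listed. It is an integral statement and needs no further connectivity assumption. It is an existence theorem; no uniqueness is claimed. The place of the tangent bundle is taken by a bundle of little discs operads, in the spirit of the particle variant of embedding calculus \cite{BW,KK}.

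The proof has two halves. In the first we assume such a bundle on the complement of the top cell. We construct the configuration spaces, and find that the bundle is then forced to extend over the top cell. In the second half we use this forced extension, and Poincar\'e bordism, to remove the obstructions to the existence of the bundles one dimension at a time. The induction is started with Galois symmetries.

Several ideas are borrowed. The comparison with Poincar\'e embeddings follows Goodwillie and Klein \cite{GK}; a gain in connectivity like that of lemma~\ref{lem-estimate} also appears in \cite{Id2}. Complements are recovered as limits as in \cite{TW}, and lemma~\ref{lem-alex} is a form of the Alexander trick of \cite{BW}. The Galois actions, and the idea of transporting them to higher dimensions by a tensor product, come from \cite{Ho,BH,BHK}. Evaluating obstructions on bordism classes is Sullivan's method for $G/PL$.

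\section{Operads, modules and Poincar\'e complexes}\label{sec-review}
This section fixes notation and recalls known facts. Categories and operads are $\infty$-categories and $\infty$-operads. Limits, colimits, fibres and orbits are meant in the homotopical sense. A map is $c$-connected if its fibres are $(c-1)$-connected.

\smallskip
Let $E_n$ be the little $n$-discs operad, with its nullary operation, and let $\sA_n$ be its group of homotopy automorphisms. By the additivity theorem \cite[\S5.1.2]{Lu}, the groupoid $\coprod_nB\sA_n$ is symmetric monoidal under the tensor product of operads. It receives a symmetric monoidal functor $V\mapsto E_V$ from inner product spaces.

An operad $O$ in this groupoid has a configuration category $\sC_O$ over the category of finite sets \cite[\S7]{BW}, \cite[\S2]{We}. Let $\sT(O)$ be the category of objects of $\sC_O$ with two marked elements in the underlying finite set. It has a terminal object. The full subcategory $\sT'(O)$ where the marks are distinct has classifying space $O(2)$. A bifunctor $O_1\times O_2\to O$ induces $\sT(O_1)\times\sT(O_2)\to\sT(O)$, and marks in a product are distinct precisely if they are distinct in one factor. So the suspension $B\sT(O)/B\sT'(O)$ of $O(2)$ is a lax symmetric monoidal functor of $O$. On $E_V$ it is $V^2/F_2(V)\simeq S^V$ with the usual products. We obtain a symmetric monoidal functor
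\[ J\co \coprod_n B\sA_n\lra \ZZ\times BG \]
extending the $J$-homomorphism. The fibre of $B\sA_n\to BG$ is connected for $n\geq1$, because $\sA_n$ contains reflections. A \emph{lift} of a stable spherical fibration of virtual rank $n$ is a lift of its classifying map to $B\sA_n$. For $\zeta$ of virtual rank $0$, a \emph{lift in rank $n$} is a lift of $\zeta+\RR^n$.

\smallskip
Fix $d\ge3$. Let $E_d^\sA$ be the colimit of the tautological family of operads over $B\sA_d$. It has one colour $D$ up to equivalence, with automorphism group $\sA_d$, and
$\map(E_d,E_d^\sA)\simeq\map(E_d,E_d)/\sA_d$; see \cite[\S2.3]{Lu} and \cite{KK}. Call a map $E_d\to E_d^\sA$ \emph{\'etale} if it comes from an equivalence of $E_d$. These maps form the contractible space $\sA_d/\sA_d$. Hence:
\begin{itemize}
\item[(E)] If $O$ is the colimit of a family of copies of $E_d$ over a space, then the space of maps $O\to E_d^\sA$ which are \'etale on each copy is contractible.
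\end{itemize}
This applies to the operad $E_M$ of discs in a $d$-manifold $M$, and to $E_{d-1}^\sA\otimes E_1$.

The objects $K=D^{\otimes k}$ of the monoidal envelope of $E_d^\sA$ are called \emph{multi-discs}. Let $\sP$ be the category of presheaves on them, with the Day convolution $\otimes$. A \emph{module} is an object $Y$ of $\sP$ with $Y(\emptyset)\simeq*$. Put
\[ F_k(Y)=Y(D^{\otimes k})/\sA_d^k,\qquad |Y|=F_1(Y), \]
and let $\tau_Y\co|Y|\to B\sA_d$ be the projection. For $K\to Y$ let $Y\smin K$ be the fibre of $F_{k+1}(Y)\to F_k(Y)$ over $K$. Then $\partial K:=K\smin K$ is a union of $k$ spheres of dimension $d-1$. A $d$-manifold $M$ determines the module $\int_MD$, again denoted by $M$, for which $F_k(M)$ has its usual meaning \cite{KK}.

We need the following description of factorization algebras with a point defect \cite[\S6.3]{Gi}, \cite{KSW}.
\begin{itemize}
\item[(C)] A constructible factorization algebra on $(\RR^n,0)$ is the same as a locally constant one on $S^{n-1}\times\RR$ together with a pointed module over its associative algebra of global sections. It is locally constant, hence an $E_n$-algebra, if the value on a small disc maps to the module by an equivalence.
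\end{itemize}

\smallskip
Let $(X,\partial X)$ be a Poincar\'e pair of dimension $d$, with $X$ simply connected. We can remove a top cell \cite{Wa}, obtaining a Poincar\'e pair $X_0$ with boundary $\partial X\sqcup S^{d-1}$. By duality, $(X_0,\partial X)$ has a relative cell structure of dimension $\le d-2$ when $d\ge5$.

A \emph{Poincar\'e embedding} of $K$ in $X$ is a space $Z$ under $\partial X\sqcup\partial K$ with an equivalence $Z\cup_{\partial K}|K|\simeq X$ under $\partial X$, such that each collapse map $X/\partial X\to|D|/\partial D$ has degree $\pm1$. The complement $Z$ is then a simply connected Poincar\'e pair. Write $t_X$ for the inverse of the Spivak fibration. The fibre of the Spivak fibration at $x$ is the spectrum of sections, trivial on $\partial X$, of $y\mapsto\Sigma^\infty_+\textup{paths}(y,x)$; see \cite{Kl2}. So the collapse map of an embedding of $D$ at $x$, taken over $X$, is a stable equivalence between $t_X(x)$ and $|D|/\partial D$. The latter is the sphere which $J$ assigns to $D$.

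\section{Configuration structures}
\begin{defn}\label{defn-config} {\rm A module $Y$ is a \emph{configuration module} if
\[ (Y\smin K)\cup_{\partial K}|K|\lra|Y| \]
is an equivalence for every $K\to Y$. A \emph{configuration structure} on a Poincar\'e complex $X$ of dimension $d$ is a configuration module $Y$ with an equivalence $|Y|\simeq X$, for which these decompositions are Poincar\'e embeddings.}
\end{defn}

Manifolds are examples. In a configuration structure, $F_k(Y)$ has an action of $\Sigma_k$, the fibre of $F_{k+1}(Y)\to F_k(Y)$ is $X$ with $k$ discs removed, and $\tau_Y$ is a lift of $t_X$. For simply connected $X$, all $F_k(Y)$ are therefore simply connected and homotopy finite.

\begin{thm}\label{thm-main}
Every simply connected Poincar\'e complex of dimension $d\ge5$ has a configuration structure.
\end{thm}

\begin{thm}\label{thm-local}
Every orientable stable spherical fibration of virtual rank $n$ on a CW complex of dimension $\le n-2$ has a lift to $B\sA_n$.
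\end{thm}

The proofs occupy the rest of the paper. (Below dimension $5$, simply connected Poincar\'e complexes are homotopy equivalent to topological manifolds, by Freedman's theorem in dimension $4$.) We begin with some formal properties. One is \emph{cancellation}: a map of spaces under $\partial K$ is an equivalence if it becomes one after attaching $|K|$. This holds because attaching $d$-cells does not change $\pi_0$ or $\pi_1$, so that we can apply the five lemma to homology with local coefficients.

Let $C$ be a configuration module which is an associative algebra in $\sP$. Write $\sF_C$ for the category of free $C$-modules $C\otimes K$. Then $C$-modules are the same as presheaves on $\sF_C$.

\begin{lem}\label{lem-sifted}
Configuration modules are closed under tensor products and sifted colimits. If a $C$-module $Y$ is a configuration module, then $\sF_C/Y$ is sifted.
\end{lem}

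\proof The case of tensor products is clear. For $K=D^{\otimes k}$, the condition in definition~\ref{defn-config} says that
\[ F_k(Y)\times|Y|\ \simeq\ F_{k+1}(Y)\cup_{(Y(K)\times\partial K)/\sA_d^k}(Y(K)\times|K|)/\sA_d^k . \]
All four terms preserve sifted colimits.

For $K_1\to Y$ and $K_2\to Y$, let $\sD$ be the category of $U\in\sF_C/Y$ with lifts of both maps to $U$. Let $S(a,b)$ be the statement that $\sD$ is weakly contractible whenever $K_1$ has $a$ discs and $K_2$ has $b$ discs. For $b=0$ there is an initial object. Assume $S(a,b)$ and $S(a+1,b)$. The second statement says that $\colim_\sD(U\smin K_1)\to Y\smin K_1$ has contractible fibres. Attaching $|K_1|$ gives $\colim_\sD|U|\simeq|Y|$. By cancellation, $\colim_\sD(U\smin K_2)\simeq Y\smin K_2$. This is $S(a,b+1)$. \qed

\medskip
By (E) there is a functor $K\mapsto K\times\RR$ from multi-discs of dimension $d-1$ to associative algebras in $\sP$. For a configuration module $T$ of dimension $d-1$ put $T\times\RR=\colim_{K\to T}K\times\RR$. By lemma~\ref{lem-sifted} this is an algebra and a configuration module, with space of points $|T|$ and bundle $\tau_T\otimes E_1$. For $D\to T$ and a short interval $I$ we have
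\begin{equation}\label{eqn-susp}
(T\times\RR)\smin(D\times I)\ \simeq\ |T|\cup_{T\smin D}|T| ,
\end{equation}
since this holds naturally for multi-discs and passes to the colimit.

If $T$ is a configuration structure on $\partial X$, a configuration structure on $X$ \emph{relative to $T$} is a $(T\times\RR)$-module $W$, with $|W|\simeq X$ under $\partial X$, which satisfies the conditions of definition~\ref{defn-config}. By (\ref{eqn-susp}), the collapse map of a disc in the collar $T\times\RR$ is the suspension of a collapse map for $T$. Therefore the lift $\tau_W$ of $t_X$ extends the lift $\tau_T\otimes E_1$.

\begin{prop}\label{prop-top}
Let $X$ be a simply connected Poincar\'e pair of dimension $d\ge5$. Suppose that $\partial X$, which may be empty, has simply connected components and a configuration structure $T$. Let $e$ be a lift of $t_X$ on $X_0$ which extends $\tau_T\otimes E_1$. Then $X$ has a configuration structure $W$ relative to $T$ such that the lift $\tau_W$ restricts to $e$. In particular $e$ extends over the top cell.
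\end{prop}

The next three sections prove this proposition.

\section{Holes hardly affect the embeddings of a disc}
Let $Z$ be a simply connected Poincar\'e pair of dimension $d\ge5$ with a boundary component $S_0=S^{d-1}$. Glue on a geometric collar $S_0\times[0,1]$.

Every Poincar\'e embedding of $K$ in $Z$ is equivalent to one given by suitably oriented discs in that collar. Indeed, the map $Z'\to Z$ from the complement is $(d-1)$-connected, so it has a section under $\partial Z\smin S_0$. By homology, the section and $\partial K$ give an equivalence $Z\vee\bigvee S^{d-1}\simeq Z'$. It remains to specify the lift of $S_0\to Z$ to $Z'$. Such lifts are classified by one integer for each disc, and up to sign these integers are the degrees of the collapse maps.

For $z\in Z$ let $\Theta(Z)$ be the space of Poincar\'e embeddings of $D$ at $z$. After trivializing $t_Z(z)$, collapse gives a map $\Theta(Z)\to G$.

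\begin{lem}\label{lem-estimate}
\textup{(i)} The map $\Theta(Z)\to G$ is $(d-1)$-connected.

\textup{(ii)} Let $K$, with $r\ge1$ discs, be Poincar\'e embedded in $Z$. For a subcollection $S\subset K$ let $Z_S$ be its complement, and choose $z\in Z_K$. Then the fibres of
\[ \Theta(Z_K)\lra\lim_{S\subsetneq K}\Theta(Z_S) \]
are $(r+1)(d-2)$-connected.
\end{lem}

\proof We treat (i) as the case $r=0$. We may assume that $K$ and $D$ lie in the collar. Each $\Theta(Z_S)$ has two components, distinguished by degree. Let $Z_S^\circ$ be the complement of $D$ in $Z_S$, and let $\Phi_S$ be the fibre of $Z_S^\circ\to Z_S$. The loop space $L_S=\Omega\Theta(Z_S)$ consists of the self-maps of $Z_S^\circ$ over $Z_S$ which fix the boundary. So it is a space of sections over $Z_S^\circ$, relative to the boundary, of a fibration with fibre $\Phi_S$. The tautological section makes this a fibration of pointed spaces.

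Removing arcs which join the holes to $S_0$ gives compatible splittings of the maps in the cube $S\mapsto L_S$. So the homotopy groups of its total fibre inject into $\pi_*L_K$. We have $Z_K^\circ\simeq Z_K\vee S^{d-1}$ and $Z_K\simeq Z\vee\bigvee_rS^{d-1}$. Let $x_1,\dots,x_r$ and $y$ be the classes of the boundary spheres of $K$ and $D$. Then $\pi_*\Phi_K$ injects into $\pi_*Z_K^\circ$, and its image contains $y$.

Apply the Goodwillie tower of the identity fibrewise. Its $m$-th layer is given by the spectrum $(\partial_m\wedge\Phi_S^{\wedge m})/\Sigma_m$, where $\partial_m$ is a wedge of spheres of dimension $1-m$; see \cite{Jo}. The fibre of $\Sigma^\infty\Phi_S$ at a point $w$ is $\Sigma^{d-1}\Sigma^\infty_+\textup{paths}(w,D)$. By Poincar\'e duality, the spectrum of sections of the $m$-th layer is the orbit spectrum of an action of $\Sigma_m$ on
\begin{equation}\label{eqn-layer}
\Sigma^{m(d-1)-d}\,\partial_m\wedge\Sigma^\infty_+\bigl(\Phi_S\times(\Omega Z_S)^{m-1}\bigr).
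\end{equation}
Here $\Phi_S$ records $w$ and the first path, and that path trivializes the Spivak fibration. Moreover $\Sigma^\infty_+\Phi_S\simeq S^0\vee\Sigma^{d-1}\Sigma^\infty_+\Omega Z_S$. The total fibre of $S\mapsto\Sigma^\infty_+\Omega Z_S$ begins in degree $r(d-2)$. Its lowest homology group is generated by the words in which each $x_i$ occurs once.

Put $q=(r+1)(d-2)-1$. The total fibre of (\ref{eqn-layer}) for $m=1$ begins in degree $q+1$, apart from a summand $S^{-1}$ when $r=0$. For $m\ge3$ it begins in degree at least $q+3$. For $m=2$ it begins in degree $q$, and its lowest group is generated by the words in the factor $\Omega Z_K$. These generators are the images of sections supported in a small disc, namely the images under $\Omega^d\Phi_K\to L_K$ of the Whitehead products
\[ [b,y]\in\pi_{q+d}\Phi_K,\qquad b=[x_{i_1},[\dots[x_{i_r},y]\dots]]. \]
Indeed $[b,y]$ is detected by $b\otimes y$ in the second layer of $\Phi_K$, and $b$ corresponds to the word $x_{i_1}\cdots x_{i_r}$.

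Put the small disc in a collar of $\partial D$. Then $\Omega^d\Phi_K\to L_K$ factors through the loop space of the space of sections over $\partial D$. The evaluation fibration for sections over $\partial D$ has fibre $\Omega^{d-1}\Phi_K$, and by a theorem of G.~W.~Whitehead its connecting homomorphism is $u\mapsto\pm[u,y]$. So the classes $[b,y]$ vanish in $L_K$. It follows that the total fibre of $S\mapsto L_S$ is $q$-connected for $r\ge1$. For $r=0$ it follows that $\pi_jL_\emptyset$ injects into the stable stem $\pi_{j+1}^s$ for $j\le d-3$.

The self-equivalences of $\partial D$ act on $\Theta(Z)$, and the composite $G(d)\to\Theta(Z)\to G$ is the standard $(d-1)$-connected map. Since the stable stems in question are finite, (i) follows by counting.

For (ii), replace each $\Theta(Z_S)$ by its fibre over a point of $G$. These fibres are simply connected by (i). By induction on $r$, so is their limit over $S\subsetneq K$. Hence the fibre in (ii) is connected, and its loop space is the total fibre of $S\mapsto L_S$. \qed

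\section{Configuration spaces are skeleta}
Let $X$, $T$ and $e$ be as in proposition~\ref{prop-top}. Put $A=S^{d-1}\times\RR$, and let $H\subset A$ be the product of the open lower hemisphere with $\RR$. We use the algebras
\[ C'=(T\times\RR)\otimes A,\qquad C=(T\times\RR)\otimes H . \]
Then $|C'|=\partial X_0$, and $|C|$ is the union of $\partial X$ with one point of the new boundary sphere.

For a morphism $U\to V$ in $\sF_{C'}$ let $V\smin U$ be the fibre of
\[ \map_{C'}(U\otimes D,V)/\sA_d\lra\map_{C'}(U,V). \]
This is a functor on the twisted arrow category. If $U=C'\otimes K$, it is $V\smin K$. In particular $\partial U:=U\smin U$ is $|C'|\sqcup\partial K$. For $U\to U'\to V$, cancellation shows that $V\smin U$ is the pushout of $V\smin U'$ and $U'\smin U$ under $\partial U'$. So $U\mapsto\partial U$ is a functor from $\sF_{C'}$ to the category of cospans of spaces.

Let $P(C'\otimes K)$ be the space of Poincar\'e embeddings of $K$ in $X_0$, and write $Z(K)$ for the complement of such an embedding. Composition of cospans makes $P$ a presheaf on $\sF_{C'}$. (The degree condition is preserved, by (\ref{eqn-susp}) in the case of discs in the collar.) So $P$ is a $C'$-module, and hence a $C$-module.

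The fibre of $P(K\otimes D)\to P(K)$ is the space of Poincar\'e embeddings of $D$ in $Z(K)$. It maps to $Z(K)$ by taking the position of $D$. Thus a map $Y\to P$ gives natural maps $Y\smin K\to Z(K)$.

\begin{lem}\label{lem-exist}
There is a map of $C$-modules $Y\to P$ such that $Y\smin K\to Z(K)$ is an equivalence for every $K\to Y$, and such that the resulting lift of $t_X$ on $|Y|\simeq X_0$ is $e$.
\end{lem}

\proof Filter $\sF_C$ by the number of discs. Every morphism factors uniquely into one whose image meets every disc and an inclusion of a subcollection. So an extension of $Y\to P$ from fewer than $k$ discs to $k$ discs is the same as an equivariant factorization of the map from the latching object to the relative matching object \cite{HRS}. After dividing by $\sA_d^k$, we must choose a factorization of $\Sigma_k$-spaces
\[ L_k\lra F_k(Y)\lra R_k . \]
Here $L_k=\colim_{U\in\sC}F_k(U)$, where $\sC$ is the category of $U\to Y$ in $\sF_C/Y$ with fewer than $k$ discs. A point of $R_k$ is a Poincar\'e embedding of $k$ discs, with compatible lifts to $Y$ of all proper subcollections.

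Let $\Delta_j\subset X_0^j$ consist of the tuples which have a repeated entry or an entry in $|C|$. For $U$ with fewer than $j$ discs, $|U|^j$ maps naturally to $\Delta_j$. So there are equivariant maps of pairs $(R_j,L_j)\to(X_0^j,\Delta_j)$. We arrange the following by induction on $k$.
\begin{itemize}
\item[(a$_k$)] $Y\smin K\to Z(K)$ is an equivalence when $K$ has $k-1$ discs.
\item[(b$_k$)] $(F_k(Y),L_k)\to(X_0^k,\Delta_k)$ is a homology equivalence.
\end{itemize}

For $k=1$ we have $L_1=|C|$. By lemma~\ref{lem-estimate}(i), collapse is a $(d-1)$-connected map from $R_1$ to the space of points of $X_0$ equipped with a lift of $t_X$. The lift $e$ is a section of the latter space over $X_0$. It agrees with the given one on $\partial X$, and we can make it agree at the remaining point of $|C|$ because the fibre of $J$ is connected. Since $(X_0,|C|)$ has dimension $\le d-2$, the section lifts to $R_1$ relative to $|C|$. We take $F_1(Y)=X_0$.

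Now let $k\ge2$ and put $m=k(d-2)$. Let $F'$ be the total space of the fibration over $F_{k-1}(Y)$ with fibres $Z(K)$. It is simply connected. The position of the last disc gives a map $R_k\to F'$, which is not equivariant. By the statements (a$_j$) for $j<k$, its fibres are those of lemma~\ref{lem-estimate}(ii) with $r=k-1$. So it is $(m+1)$-connected.

We claim that $(F',L_k)\to(X_0^k,\Delta_k)$ is a homology equivalence. First, the maps
\begin{equation}\label{eqn-diag}
\colim_{U\in\sC}|U|^{k-1}\lra X_0^{k-1},\qquad\colim_{U\in\sC}|U|^k\lra\Delta_k
\end{equation}
are homology equivalences. To see this, filter the sources by the number $j$ of discs in $U$, and the targets by the number $j$ of distinct entries outside $|C|$. The maps of filtration quotients have the form
\[ (F_j(Y)/L_j\wedge N_+)/\Sigma_j\lra(X_0^j/\Delta_j\wedge N_+)/\Sigma_j , \]
where $N$ is the space of tuples in $|C|\sqcup\{1,\dots,j\}$ in which each of $1,\dots,j$ occurs. Now use (b$_j$).

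For $K\to U\to Y$, the cofibre of $U\smin K\to Z(K)$ is $X_0/|U|$. Together with (\ref{eqn-diag}), this identifies $F'/L_k\to X_0^k/\Delta_k$ in homology with
\[ \colim_{U\in\sC}\,F_{k-1}(U)_+\wedge X_0/|U|\ \lra\ \colim_{U\in\sC}\,|U|^{k-1}_+\wedge X_0/|U| . \]
The functor $U\mapsto\Sigma^\infty(|U|^{k-1}/F_{k-1}(U))$ has vanishing cross-effects of order $\ge k-1$ in the discs of $U$. It is therefore a colimit of shifts of functors $\Sigma^\infty_+U(K)$, where $K$ has at most $k-2$ discs. For such $K$, the space $\colim_\sC U(K)_+\wedge X_0/|U|$ is the cofibre of the map of fibrations over $Y(K)$ with fibres $Y\smin K\to Z(K)$. It is contractible by the statements (a$_j$) for $j<k$. This proves the claim.

So the equivariant map $H_i(R_k,L_k)\to H_i(X_0^k,\Delta_k)$ is bijective for $i\le m$. The chain complex of $(X_0^k,\Delta_k)$ is equivalent to a complex of free $\ZZ[\Sigma_k]$-modules in degrees $\le m$, because $(X_0,|C|)$ has dimension $\le d-2$.

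Attach free $\Sigma_k$-cells of dimension $<m$ to $L_k$ to obtain an $(m-1)$-connected map $F''\to R_k$. The cone of $C_*(F'',L_k)\to C_*(X_0^k,\Delta_k)$ is a free complex in degrees $\le m$. Its only homology group is $H_m(R_k,F'')=\pi_m(R_k,F'')$, which is therefore projective. By attaching infinitely many more $(m-1)$-cells trivially we can make this module free. Attach free $m$-cells along a basis, and call the result $F_k(Y)$. Then (b$_k$) holds. By the claim, $F_k(Y)\to F'$ is a homology equivalence of simply connected spaces. This gives (a$_k$). \qed

\section{The top cell comes for free}
The module $Y$ of lemma~\ref{lem-exist} is a configuration module. So far only the lower half $H$ of the collar $A$ acts on it. We shall recover the other half as an endomorphism algebra.

\begin{lem}\label{lem-limit}
Let $i\mapsto Z_i$ be a contravariant functor on a sifted category, and let $Z\to\lim Z_i$ be a map. Suppose that $Z$ and all $Z_i$ are simply connected of finite type, and that $\colim C^*(Z_i)\to C^*(Z)$ is an equivalence. Then $Z\simeq\lim Z_i$.
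\end{lem}

\proof Since the indexing category is sifted, the colimit is also a colimit of $E_\infty$-algebras. For a simply connected space of finite type, the $p$-completion is the space of $E_\infty$-maps from its $\overline\FF_p$-cochains to $\overline\FF_p$; see \cite{Man}. The rationalization, and the rationalization of the profinite completion, are the spaces of maps from its rational cochains to $\QQ$ and to $\hat\ZZ\otimes\QQ$; see \cite{Su}. So the assertion holds for three corners of the arithmetic square, and hence for the fourth. \qed

\medskip
Let $H_+\subset A$ correspond to the upper hemisphere, and let $Q=S^{d-2}\times\RR\times\RR$ be a neighbourhood of the equator. Then $Q$ is an associative algebra in $\alg(\sP)$. It acts on $H$ from the right and on $H_+$ from the left, and $H\otimes_QH_+\simeq A$ in $\alg(\sP)$.

Let $H'$ be the reduced endomorphism algebra of the $C$-module $Y$; see \cite[\S4.7.1]{Lu}. Thus $H'(K)$ is the fibre of
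\[ \map_C(Y\otimes K,Y)\lra\map_C(Y,Y) \]
over the identity. For an algebra $S$ with $S(\emptyset)\simeq*$, a map $S\to H'$ is an extension of the action of $H$ on the $(T\times\RR)$-module $Y$ to an action of $H\otimes S$. The right action of $Q$ on $H$ induces a left action on this functor of $S$. By the Yoneda lemma, $H'$ is a left $Q$-module in $\alg(\sP)$, and $H\otimes_QH'$ acts on the $(T\times\RR)$-module $Y$.

\begin{lem}\label{lem-alex}
The pointed $Q$-modules $H'$ and $H_+$ are equivalent.
\end{lem}

\proof Let $D\subset Q$ be the subalgebra given by a small disc in $S^{d-2}\times\RR$. We first show that $D\to Q\to H'$ is an equivalence. By induction on the number of points, it suffices to show that $D\smin K\to H'\smin K$ is an equivalence for every $K\to D$. Write $Y$ as the colimit of the objects $V$ of $\sF_C/Y$. Then
\[ H'\smin K\ \simeq\ \lim_V\,Y\smin(V\otimes K)\ \simeq\ \lim_V\,Z(V\otimes K), \]
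where $Z(V\otimes K)$ is the complement of $K$ and of the discs of $V$. Poincar\'e duality gives equivalences
\[ C^*(Z(V))\ \simeq\ \Sigma^{-d}C_*\bigl(X_0,\ |V|\cup_{|C|}\partial X_0\bigr), \]
natural in $V$. The colimit of the spaces $|V|\cup_{|C|}\partial X_0$ is $X_0\vee S^{d-1}$. So $\colim_VC^*(Z(V))$ is $\ZZ$ in degree $0$, generated by the unit.

Attaching $|K|$ turns $Z(V\otimes K)$ into $Z(V)$, and turns $D\smin K$ into a point. Hence $\colim_VC^*(Z(V\otimes K))\to C^*(D\smin K)$ is an equivalence. Lemmas~\ref{lem-sifted} and~\ref{lem-limit} now show that $D\smin K\simeq H'\smin K$.

By (C), the module $H'$ extends the tautological factorization algebra on $\RR^{d-1}\smin0$, with values in $\alg(\sP)$, to a locally constant one on $\RR^{d-1}$. Its values on discs have underlying object $D$. So it is a map of operads $E_{\RR^{d-1}}\otimes E_1\to E_d^\sA$. This map is \'etale, because it is so away from the origin. By (E) it is equivalent to the tautological map. By (E) again, the equivalence can be taken to be the identity over $\RR^{d-1}\smin0$. Passing to global sections gives $H'\simeq H_+$. \qed

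\medskip
\emph{Proof of proposition~\ref{prop-top}.} By lemma~\ref{lem-alex}, the action of $H$ on $Y$ extends to an action of $A$ commuting with $T\times\RR$. For $K\to Y$ this gives a map $S^{d-1}=|A|\to Y\smin K\simeq Z(K)$. It agrees, naturally in $K$, with the inclusion of the boundary sphere of $X_0$. On the lower hemisphere this holds because $Y\to P$ is a map of $H$-modules. For the same reason $Y\to P$ respects the actions of $Q$. On the upper hemisphere the two maps come from the actions of $H'$ on $Y$ and of $H_+$ on $P$, which commute with $C$. They are therefore two nullhomotopies of the same map $|Q|\to\lim_VZ(V)$, and we have just seen that this limit is contractible.

Let $W=Y\otimes_A\RR^d$, where $A$ acts on $\RR^d$ through a collar at infinity. This is a $(T\times\RR)$-module, and it is a configuration module by lemma~\ref{lem-sifted}. We have $|W|\simeq X_0\cup D^d=X$. By cancellation, $W\smin K\simeq Z(K)\cup D^d$ for $K\to Y$. So at points of $X_0$ the collapse maps of $W$ are those of $Y$. Since $X$ is connected, all collapse maps have degree $\pm1$, and the lift $\tau_W$ restricts to $e$. \qed

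\section{Galois symmetries supply the first cells}
Write $B=BSG$. Its reduced homology groups are finite. Choose a minimal CW structure. Thus each $j$-cell is either a cycle, or has boundary $mz$ for a $(j-1)$-cell $z$ whose homology class has order $m$; different cells have different $z$. Let $B_{(j)}$ be the union of the skeleton $B^j$ with the $(j+1)$-cells of the second kind. It has finite reduced homology. We can assume that $B_{(2)}=S^2\cup_2e^3$ maps to $B$ through $BSO$.

\smallskip
Let $p$ be a prime. Write $\hat E_n$ for the aritywise pro-$p$ completion of $E_n$, and $\hat\sA_n$ for its automorphism group. For $n\ge3$ this completion is equivalent to ordinary $p$-completion. A \emph{$p$-adic lift} is defined like a lift, using $B\hat\sA_n$ and $p$-complete spherical fibrations.

These lifts can be stabilized, as in \cite{BH}. Let $\mathcal O$ be an operad whose dendroidal nerve takes values in $p$-profinite spaces, and let $R$ be any operad. The nerve of $\alg_R(\mathcal O)$ consists of limits of values of the nerve of $\mathcal O$, so it also takes values in $p$-profinite spaces. Thus $\map(O\otimes R,\mathcal O)$ depends only on the completion of $O$. By the Yoneda lemma, equivalences of $\hat E_V$ induce equivalences of $\hat E_{V\oplus V'}$, naturally in $V'$ and compatibly with further stabilization.

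\begin{lem}\label{lem-integral}
Let $(Z,Z')$ be a CW pair with $Z$ simply connected, with finite relative homology groups, and with relative cells of dimension $\ge3$. Let $Z\to B$ be a map with a lift in rank $n\ge3$ on $Z'$. If for every $p$ this lift has an extension to a $p$-adic lift on $Z$, then it extends to a lift on $Z$ which induces all of them.
\end{lem}

\proof The fibre of $\map(E_n,E_n)\to\map(E_n,\prod_p\hat E_n)$ is a limit of fibres of profinite completion maps of simply connected spaces of finite type. The power maps on the loop spaces of these fibres are equivalences, and this property passes to limits. So the fibre of $B\sA_n\to\prod_pB\hat\sA_n$ has uniquely divisible homotopy groups in degrees $\ge2$. The corresponding map for $BG$ has discrete fibres. All obstruction groups therefore vanish. \qed

\medskip
Let $E^+$ be the operad $E_{S^2}$ with one more colour $\top$, the operations into $\top$ being the configurations of discs in $S^2$. Boavida de Brito, Horel and Kosanovi\'c \cite{BHK} realize the diagram of strata of the compactified configuration spaces of $\CP^1$, indexed by forests, by log schemes over $\QQ$. That diagram is the nerve of $E^+$ on trees without leaves, which is all one needs for unital operads; compare \cite[\S4]{We}. So $\textup{Gal}(\overline\QQ/\QQ)$ acts on the pro-$p$ completion of $E^+$. On $H_2(S^2)$ and on the circle of binary operations it acts by the cyclotomic character.

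Given an integer $\ell$ prime to $p$, choose an element whose $p$-adic cyclotomic character is $\ell$. Let $\sigma$ be the automorphism of $\hat E_2$ which it induces at a point of $S^2$. The spaces of $\hat E_2$ are aspherical, and their components are generated by a binary operation. Hence $\hat\sA_2$ has fundamental group $\ZZ_p$, given by rotations, and no higher homotopy groups; compare \cite{Ho}. Conjugation by $\sigma$ acts on $\ZZ_p$ by $\ell$. It follows that a complex line bundle $L$ on a simply connected base has an equivalence
\[ \sigma_L\co\hat E_L\lra\hat E_{L^\ell} \]
which is $\sigma$ at the base point, and that this is unique up to homotopy.

\begin{lem}\label{lem-cone}
For $L=TS^2$, the equivalence $\sigma_L\otimes E_1$ is homotopic to a constant one, for suitable trivializations of $L\oplus\RR$ and $L^\ell\oplus\RR$.
\end{lem}

\proof Adjoin a colour $\top$ to $\alg_{E_1}(\hat E_3)$ as follows. An operation $(a_1,\dots,a_k)\to\top$ is an action of the algebra $a_1\otimes\cdots\otimes a_k$ on the generating object, in the monoidal envelope of $\hat E_3$. Call the resulting operad $\mathcal O$. Its nerve is made from spaces of the form $\map(R,\hat E_3)$, functorially in the trees, so it takes values in $p$-profinite spaces.

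By (C), a map $E^+\to\mathcal O$ preserving $\top$ is a constructible algebra on $(\RR^3,0)$ with values in $\hat E_3$. The unary operations of $\hat E_3$ are invertible, so it is locally constant. Consequently the associated family of maps $E_{T_xS^2\oplus\RR}\to\hat E_3$, for $x\in S^2$, extends over $\RR^3$ and is homotopic to a constant family.

Take the tautological map $E^+\to\mathcal O$ and precompose it with the Galois automorphism. By uniqueness of $\sigma_L$, the associated family is $\sigma_L\otimes E_1$ followed by a linear trivialization of $L^\ell\oplus\RR$. \qed

\begin{lem}\label{lem-base}
For $j=2,3,4$ the inclusion $B_{(j)}\to B$ has a lift in rank $j+2$, and each of these lifts extends the stabilization of the previous one.
\end{lem}

\proof Let $L$ be the tautological line bundle on $\CP^2$. The reduced real $K$-group of $\CP^2$ is generated by $L$ and detected by $p_1$, and $J(\CP^2)=\ZZ/24$. So there is a map $\eta\co\CP^2\to G/O$ with $p_1=24$. Its restriction to $\CP^1$ generates $\pi_2(G/O)=\ZZ/2$, because the generator of $\pi_4(G/O)=\ZZ$ has $p_1=\pm48$. Also $\pi_3(G/O)=0$.

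Form $\Gamma$ from $\CP^2$ by attaching a $3$-cell to $\CP^1$ with degree $2$, and attaching $S^2\times S^2$ along the fold map of $S^2\vee S^2$. Extend $\eta$ to $\Gamma$, using the Whitney sum on $S^2\times S^2$. This map is $4$-connected. Indeed both spaces have $H_2=\ZZ/2$ and $H_3=0$. The group $H_4(G/O)$ is an extension of $H_4(K(\ZZ/2,2))=\ZZ/4$ by $\pi_4$. Here $[\CP^2]$ generates the quotient, and $2[\CP^2]-[S^2\times S^2]$ is a spherical class with $p_1=48$.

Fix $p$. By a \emph{realization} of a map $\theta$ to $G/O$, starting from a vector bundle $\xi$, we mean a vector bundle $\xi'$ stably isomorphic to $\xi+\theta$ and an equivalence $\hat E_\xi\simeq\hat E_{\xi'}$ which lifts the given stable fibre homotopy equivalence. We realize $\eta$ on $\Gamma$, starting from the trivial bundle, in rank $4$ on the $2$-skeleton, rank $5$ on the $3$-skeleton and rank $6$ on all of $\Gamma$.

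Take $(\ell,m)=(5,1)$ if $p\ne5$ and $(\ell,m)=(3,3)$ if $p=5$, so that $m(\ell^2-1)=24$. On a complex of dimension $\le n-2$, any bundle of rank $n$ has $L$ as a summand. Replace that summand by $L^\ell$ using $\sigma_L$, and do this $m$ times. We make the choices first on $\CP^1$ in rank $4$, and then extend them over $\CP^2$ in rank $6$. Precompose with a constant automorphism to obtain the identity at the base point. The new bundle has $p_1=24$. There are no essential based maps from $\CP^2$ to $SG$ or its $p$-completion, because the square of the stable Hopf map has nonzero product with the Hopf map and $\pi_4^s=0$. So we have realized $\eta$ on $\CP^2$. Let $\kappa\in\pi_2(\hat\sA_4/O(4))$ be the restriction to $\CP^1$.

Pull $\kappa$ back along a map of degree $2$ and stabilize to rank $5$. Then each of the $m$ steps uses an embedding of $TS^2$ in the trivial bundle $\RR^5$. Any such embedding is homotopic to $TS^2\subset\RR^3\subset\RR^5$. So each step is constant by lemma~\ref{lem-cone}, and $2\kappa=0$ in rank $5$. The nullhomotopy realizes $\eta$ on the $3$-cell, since $\pi_3O\to\pi_3G$ is onto and $\pi_2O=0$. On $S^2\times S^2$, apply $\kappa$ for the first factor in rank $6$. The resulting bundle is trivial, so we can split off $\RR^4$ and apply $\kappa$ for the second factor.

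Now $BSO\times G/O$ receives a $4$-connected map from
\[ \Gamma'=(BSO^{(4)}\vee\Gamma)\cup(e^2\times e^2). \]
For $3\le n\le6$, the $(n-2)$-skeleton of $\Gamma'$ carries bundles $\xi,\xi'$ of rank $n$ and a realization between them, compatibly as $n$ varies. On the first summand use the identity. On the product cell apply $\kappa$ to the second summand of $L\oplus\RR^4$.

Let $B'_n$ be the double mapping cylinder of the two classifying maps from that skeleton to $BSO(n)$. Then $B'_n\to B$ has a $p$-adic lift in rank $n$. This map is $(n-1)$-connected. Indeed the fibre over $B$ of the double mapping cylinder of $BSO\leftarrow BSO\times G/O\to BSO$ is the join of $G/O$ with itself, which is $4$-connected. So we can lift $B^j\to B$ to $B'_{j+1}$ for $2\le j\le5$, compatibly, and through $BSO(4)$ on $B_{(2)}$.

This gives compatible $p$-adic lifts on $B_{(j)}\subset B^{j+1}$ in rank $j+2$, for all $p$. On $B_{(2)}$ they all come from one vector bundle. Apply lemma~\ref{lem-integral} twice. \qed

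\medskip
One more consequence of the Galois action will be needed at odd primes.

\begin{lem}\label{lem-odd}
For every odd prime $p$ there is a based CW complex $M_p$ of finite type, with all other cells of dimension $\ge4$, and a based map $M_p\to B\sA_4$, such that the Milnor primitives $Q_i$ for $i\ge1$ are nonzero on the mod $p$ Thom class.
\end{lem}

\proof Let $\ell$ be a primitive root modulo $p^2$. Let $\Lambda$ be the mapping torus of the self-map of $\CP^\infty$ which classifies $L^\ell$. Glue the bundle $\hat E_{L\oplus\RR^2}$ by $(1\otimes\sigma^{-1})(\sigma_L\otimes1)$. The monodromy around the base circle is homotopic to the identity, since the interchange of the two planes lies in $SO(4)$. So the bundle descends to $\Lambda/S^1$.

This space is simply connected. Its reduced homology is $\ZZ/(\ell^j-1)$ in degree $2j$ and zero in odd degrees. Let $M_p$ be its $p$-primary wedge summand, which begins in dimension $2p-2\ge4$. By lemma~\ref{lem-integral}, with trivial bundles at the other primes, the bundle on $M_p$ comes from a map to $B\sA_4$.

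The $(p-1)$-fold cyclic cover of $\Lambda$ has mod $p$ cohomology $\FF_p[x]\otimes\Lambda[u]$ with $|x|=2$, $|u|=1$, and we can scale $u$ so that $\beta x=ux$. The recursion for the Milnor primitives gives $Q_ix=\pm ux^{p^i}$. On this cover our spherical fibration is the sum of one with Euler class $x$ and one pulled back from the circle. So $Q_i$ is nonzero on its Thom class for $i\ge1$. \qed

\section{Poincar\'e complexes supply the rest}
We construct lifts $s_j$ of $B^j\to B$ in rank $j+2$, such that $s_j$ extends $s_{j-1}\otimes E_1$. Lemma~\ref{lem-base} provides them for $j\le4$. Suppose that $d\ge5$ and that we have them for $j<d$.

Let $\Pi_n$ be $\pi_{d-1}$ of the fibre of $B\sA_n\to BG$. The obstruction to finding $s_d$ is a cellular cocycle
\[ c\in C^d(B;\Pi_{d+2}). \]
(All base spaces below are simply connected, so the coefficients are untwisted.) We are free to change $s_{d-1}$ on each $(d-1)$-cell by an element of $\Pi_{d+1}$.

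We want to evaluate $c$ on Poincar\'e complexes. Their Spivak fibrations satisfy the Wu relations, so they do not represent all homology classes of $B$. The remedy is to twist by fibrations whose lifts cost no extra rank. Let $M$ be the product of $d$ copies of $M_p$ for each odd prime $p\le d$, and let $\alpha$ be the sum of their spherical fibrations, normalized to virtual rank $0$. Let $\Omega_j$ be the bordism group of $j$-dimensional Poincar\'e complexes $Y$ with an oriented vector bundle $\xi$ of rank $j$, maps to $M$ and to $B$, and an equivalence
\begin{equation}\label{eqn-structure}
t_Y\simeq\xi+\alpha+\zeta .
\end{equation}
Here $\zeta$ is the map to $B$, and $\xi$ matters only stably.

\begin{lem}\label{lem-bordism}
For $5\le j\le d$, every element of $H_j(B)$ is $\zeta_*[Y]$ for an element $Y$ of $\Omega_j$ of the same order.
\end{lem}

\proof The space $BSO\times M\times B$ is simply connected. So for $j\ge5$ we have the Levitt--Jones--Quinn exact sequence
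\[ N_{j+1}\xrightarrow{\ \partial\ }L_j(\ZZ)\lra\Omega_j\lra N_j\xrightarrow{\ \partial\ }L_{j-1}(\ZZ), \]
where $N_j=\pi_j(MSO\wedge M^{-\alpha}\wedge MSG)$ is the bordism group of normal spaces; see \cite{HV} and \cite[\S8]{Ra}. If a closed normal space is made by capping off the two ends of the mapping cylinder of a degree one normal map, then $\partial$ takes it to the surgery obstruction of that map. Bordism classes and nullbordisms in $\Omega_*$ can be made simply connected by surgery on circles \cite{HV}.

First we show that $N_j\to H_j(B)=H_j(MSG)$ is split onto. At the prime $2$ this holds because $H\ZZ$ splits off $MSO$. Let $p$ be odd. We may assume $p\le d$, since otherwise there is no $p$-torsion in $H_j(B)$. The Thom class gives a map
\[ H_*(MSO\wedge M^{-\alpha};\FF_p)\lra H_*(H\ZZ;\FF_p)=\FF_p[\xi_1,\xi_2,\dots]\otimes\Lambda[\tau_1,\tau_2,\dots]. \]
The factor $MSO$ maps onto the polynomial part. By lemma~\ref{lem-odd}, each factor $M_p$ contributes every $\tau_i$ modulo decomposables. So the map is onto in degrees $\le d+1$. The $p$-primary integral homology of $H\ZZ$ has exponent $p$ in positive degrees. Hence the corresponding map on $p$-local homology is split onto in degrees $\le d$. Finally $MSG$ is a wedge of Eilenberg--Mac\,Lane spectra \cite{PT}, hence an $H\ZZ$-module. Tensoring with it over $H\ZZ$ gives the splitting.

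Next we make two elements of $\pi_*MSG$. Let $v\in\pi_3MSG$ be obtained by capping off the normal map $S^1\times S^1\to S^2$ of Kervaire invariant one. We have $2v=0$, because $\pi_3MSG$ injects into $H_3(B)=\ZZ/2$. Let $w\in\pi_4MSG$ be the class of $\CP^2$. We have $8w=0$, because there is a degree one normal map $\CP^2\#8\overline{\CP}{}^2\to\CP^2$. For $a\ge1$ form the products $\CP^{2a}\times v$ and $\CP^{2a}\times w$, taking for $\xi$ the tangent bundle of the first factor. They map to zero in $H_*(B)$ for dimension reasons. The first has $\partial\ne0$ by the product formula. The second is a manifold of signature $1$.

Lift the given homology class to $x\in N_j$ of the same order $m$. If $\partial x\ne0$, then $j\equiv3$ mod $4$ and $m$ is even, and we add $\CP^{2a}\times v$. So we may assume that $x$ lifts to $Y\in\Omega_j$. Then $mY$ comes from $L_j(\ZZ)$. This group vanishes for odd $j$. For $j\equiv2$ mod $4$ it maps to zero in $\Omega_j$, because of $\CP^{2a}\times v$.

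For $j\equiv0$ mod $4$, the signature $s$ of $Y$ satisfies $8\mid ms$. Subtract $s$ copies of $\CP^{2a}\times w$. Then $mY$ still comes from $L_j(\ZZ)$, and it has signature $0$. Since the signature is injective on $L_j(\ZZ)$, we get $mY=0$. \qed

\medskip
We now explain how to twist. Let $\sJ$ be the category of inner product spaces and isometric embeddings. Then $V\mapsto B\sA_{\dim V}$ is a lax symmetric monoidal functor on $\sJ$. It maps to the constant functor $BG$ by $O\mapsto J(O)-V$.

Consider functors $\sK$ on $\sJ$ which are obtained from the one-point functor by attaching cells $D^i\times\sJ(\RR^g,-)$ with $i\ge2$. We call $g$ the rank of such a cell. The colimit $\sK(\infty)$ is a CW complex with the corresponding cells. The Stiefel manifold $\sJ(\RR^g,V)$ is $(\dim V-g-1)$-connected. So if $g\le i+2$ for all cells, then
\begin{equation}\label{eqn-conn}
\sK(V)\lra\sK(\infty)\quad\text{is $(\dim V-2)$-connected.}
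\end{equation}
Day convolution of such functors multiplies the cells and adds their ranks.

The skeleta of $B^{d-1}$ define such a functor, with $i$-cells of rank $i+2$. The lifts $s_j$ define a natural map from it to $B\sA_{\dim V}$ over $BG$. In the same way $M_p$ gives a functor with cells of rank $4\le i$, and a natural map. Let $\sK$ be the Day convolution of the first functor with one of the second kind for each factor of $M$. Then $\sK(\infty)=M\times B^{d-1}$, statement (\ref{eqn-conn}) holds, and there is a natural map $\sK(V)\to B\sA_{\dim V}$.

Suppose that a space carries a vector bundle $\xi$ and a map to $M\times B^{d-1}$. Call a lift of that map to the associated bundle $\sK(\xi)$ a \emph{$\xi$-presentation}. It determines a lift of $\xi+\alpha+\zeta$. By (\ref{eqn-conn}), presentations exist and can be extended on cells of dimension $\le\operatorname{rank}\xi-2$.

\begin{lem}\label{lem-eval}
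Let $W$ be a simply connected Poincar\'e pair of dimension $d$ with a structure \textup{(\ref{eqn-structure})}, such that $\zeta(W)\subset B^d$ and $\zeta(W_0)\subset B^{d-1}$. For any $(\xi\oplus\RR^2)$-presentation on $W_0$, the obstruction to extending the resulting lift over the top cell is $c(\zeta_*[W])$.
\end{lem}

\proof The map $\sK(\RR^{d+2})\to M\times B^{d-1}$ is $d$-connected. So the first nonzero relative homotopy group of $\sK(\RR^{d+2})\to M\times B^d$ is the cellular chain group $C_d(B)$, in degree $d$. The obstruction to extending the presentation is therefore the same as the obstruction to compressing $\zeta$ into $B^{d-1}$ relative to $W_0$. That is the chain $\zeta_*[W]$. The natural map to $B\sA_{d+2}$ induces the homomorphism $c$ on $C_d(B)$, as we see by restricting to the base point of $M$. \qed

\medskip
We can now remove the obstruction. First, $c$ vanishes on cycles. By lemma~\ref{lem-bordism}, any class in $H_d(B)$ is represented by a closed simply connected $W$. Since $W_0$ has dimension $\le d-2$, it has a $\xi$-presentation. By proposition~\ref{prop-top}, the resulting lift of $t_W$ extends over the top cell. So does its stabilization, and lemma~\ref{lem-eval} gives $c(\zeta_*[W])=0$. For $d=5$ this finishes the step, because $s_4$ extends over $B_{(4)}$ by lemma~\ref{lem-base}.

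Let $d\ge6$, and let $b$ be a $d$-cell with boundary $mz$. By lemma~\ref{lem-bordism} there are a closed simply connected $Y$ of dimension $d-1$ representing $z$, and a simply connected $W$ with $\partial W=mY$. We can arrange that $\zeta(Y)\subset B^{d-1}$. We can also arrange that $\zeta_*[Y]=z$ as a chain, by adding attaching maps of $d$-cells on the top cell of $Y$. Then $\zeta_*[W]-b$ is a cycle.

Choose a $\xi$-presentation on $Y_0$. By proposition~\ref{prop-top}, the resulting lift of $t_Y$ is the restriction of $\tau_T$ for a configuration structure $T$ on $Y$. The presentation also extends over $Y$ after adding $\RR^2$ to $\xi$. This gives a second lift on $Y$ in rank $d+1$. It agrees with $\tau_T\otimes E_2$ on $Y_0$, so the two differ by an element of $\Pi_{d+1}$.

Change $s_{d-1}$ on the cell $z$ by that element. The lift on $Y_0$ is unaffected. In rank $d+2$ the lift on $Y$ given by the presentation changes by the stabilization of that element, because $\zeta_*[Y]=z$ and $\sJ(\RR^{d+1},\RR^{d+2})$ is connected. So the two lifts on $Y$ now agree in rank $d+2$, relative to $Y_0$. The changes needed for different cells $b$ do not interfere, and they do not alter $c$ on cycles.

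The space $W_0$ is obtained from $\partial W$ by attaching cells of dimension $\le d-2$. The attaching maps can be made to miss the top cells of $\partial W$. Extend the presentation from the copies of $Y_0$ over these new cells, in rank $d$. Together with $\tau_T\otimes E_1$ on the top cells of the boundary, this gives a lift $e$ of $t_W$ on $W_0$ which extends $\tau_T\otimes E_1$. By our change of $s_{d-1}$, the lift $e\otimes E_2$ comes from a $(\xi\oplus\RR^2)$-presentation on all of $W_0$. Proposition~\ref{prop-top} says that $e$ extends over the top cell of $W$. By lemma~\ref{lem-eval},
\[ c(b)=c(\zeta_*[W])=0 . \]
So $c=0$, and $s_d$ exists. This completes the induction.

\medskip
Theorem~\ref{thm-local} follows, since a map from a complex of dimension $\le n-2$ to $B$ can be deformed into $B^{n-2}$, where we have the lift $s_{n-2}$ in rank $n$. For theorem~\ref{thm-main}, the space $X_0$ has dimension $\le d-2$, so $t_X$ has a lift on $X_0$ by theorem~\ref{thm-local}. Proposition~\ref{prop-top}, with empty boundary, turns that lift into a configuration structure on $X$.

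\end{document}
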